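\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs,a4wide,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{deff}{Definition}[section]
\newtheorem{prop}[deff]{Proposition}
\newtheorem{thm}[deff]{Theorem}
\newtheorem{lm}[deff]{Lemma}
\newtheorem{cor}[deff]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[deff]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{{\rm X}}
\newcommand{\Y}{{\rm Y}}
\newcommand{\Z}{{\rm Z}}
\newcommand{\sfd}{{\sf d}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\ric}{{\rm Ric}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\hess}{\operatorname{Hess}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\CD}{{\sf CD}}
\newcommand{\RCD}{{\sf RCD}}
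\newcommand{\ch}{{\sf Ch}}
\newcommand{\Lip}{{\rm Lip}}
\newcommand{\lipa}{{\rm lip}_a}
\renewcommand{\d}{{\rm d}}
\newcommand{\lims}{\varlimsup}
\newcommand{\limi}{\varliminf}
\newcommand{\weakto}{\rightharpoonup}
\newcommand{\eps}{\varepsilon}

\title{Branching geodesics and Nash embeddings\\ under dimension-free Ricci bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the compact geodesic spaces that embed isometrically in an $\RCD(K,\infty)$ space. Whatever the value of $K$, they are exactly those admitting a length-preserving embedding in a Hilbert space, and each of them can be found inside a limit of closed manifolds with $\ric\geq K$. Two consequences are:
\begin{itemize}
\item[i)] geodesics in $\RCD(K,\infty)$ spaces can branch, even if the space is a smooth weighted $3$-manifold outside a negligible set;
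\item[ii)] Nash's embedding theorem holds, with a Hilbert target, for every compact $\RCD(K,\infty)$ space.
\end{itemize}
We also show that these embeddings lift along sequences converging in concentration.

It was known that $\RCD(K,\infty)$ spaces are essentially non-branching (\cite{RS14}) and that $\RCD(K,N)$ spaces with $N<\infty$ are non-branching (\cite{De25}). By i), the latter result does not extend to $N=\infty$.
\end{abstract}

\tableofcontents

\section{Introduction}
A geodesic space is \emph{non-branching} if two minimizing geodesics parametrized on $[0,1]$ which agree on an initial interval agree everywhere. A lower bound on the sectional curvature in the sense of Alexandrov has this effect. Whether the same is true for the Ricci curvature has been one of the guiding questions in the study of nonsmooth spaces.

The condition $\CD(K,N)$ of Lott--Villani and Sturm is not enough, as $\R^n$ with the sup norm shows (see \cite{Oh14}, \cite{Ma22} for subtler examples). For the Riemannian class $\RCD$ of \cite{AGS14}, which excludes Finsler geometries, two positive results are available.

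\begin{thm}[\cite{RS14}]
$\RCD(K,\infty)$ spaces are essentially non-branching: every optimal geodesic plan between absolutely continuous measures with finite second moment is concentrated on a set of non-branching geodesics.
\end{thm}

\begin{thm}[\cite{De25}]\label{teo:deng}
If $N<\infty$, then $\RCD(K,N)$ spaces are non-branching.
\end{thm}

The second theorem builds on \cite{CN12}, and its proof depends on $N$ throughout. To our knowledge, it has remained open since \cite{RS14} whether $\RCD(K,\infty)$ spaces are non-branching. This is the class that one meets when the dimension is allowed to diverge. The relevant notion of limit is then Gromov's convergence in concentration (see \cite{Sh16}, and \cite{GSV26} for recent developments), which is weaker than measured Gromov--Hausdorff (mGH) convergence.

\begin{thm}[\cite{FS13}, \cite{OY19}, \cite{GV24}]\label{teo:stab}
A limit in concentration of $\RCD(K,\infty)$ spaces is $\RCD(K,\infty)$. Along the sequence, the Cheeger energies Mosco-converge and the heat flows converge.
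\end{thm}

These results describe analysis on the limit, but say little about its distance function. In this paper we answer the question on branching in the negative. Here and below reference measures are probabilities with full support, and a \emph{tripod} is the tree made of three segments with a common endpoint.

\begin{thm}\label{teo:branching}
For every $K\in\R$ there is a compact $\RCD(K,\infty)$ space containing an isometric copy of a tripod. In particular, it has branching geodesics. The space is homeomorphic to $[-1,1]\times S^2$, its interior is a smooth weighted Riemannian manifold of full measure, and it is an mGH limit of closed Riemannian manifolds with $\ric>K$.
\end{thm}

The tripod is an instance of a complete classification. A \emph{Nash embedding} of a compact metric space is a $1$-Lipschitz injective map into $\ell^2$ which preserves the length of every continuous curve.

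\begin{thm}\label{teo:main}
Let $\Y$ be a compact geodesic space and $K\in\R$. The following are equivalent:
\begin{enumerate}[i)]
\item $\Y$ has a Nash embedding;
\item $\Y$ embeds isometrically in a compact mGH limit of closed manifolds with $\ric\geq K$;
\item $\Y$ embeds isometrically in a limit in concentration of closed manifolds with $\ric\geq K$;
\item $\Y$ embeds isometrically in an $\RCD(K,\infty)$ space.
\end{enumerate}
\end{thm}

Item i) does not involve $K$. Thus graphs, hyperbolic manifolds and sub-Riemannian manifolds all occur inside $\RCD(1,\infty)$ spaces, while no square of a non-Euclidean normed plane occurs in any $\RCD(K,\infty)$ space.

The implication iv)$\Rightarrow$i) appears to be new also for $\RCD(K,N)$ spaces and for Ricci limits. Length-preserving maps into Euclidean spaces were studied by Petrunin \cite{Pe11}, who characterized their domains as inverse limits of polyhedra, and by Le Donne \cite{LD13}, who treated sub-Riemannian manifolds and the Finsler obstruction. For $\RCD(K,N)$ spaces, the heat kernel embeddings of \cite{AHPT21} recover the metric tensor only asymptotically and in an integral sense.

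Parts of our argument resemble the approach of Gigli and Vincini \cite{GV24} to Theorem \ref{teo:stab}. They view the converging spaces as fibrations over the limit, with no control on sets of small measure. Their key step is a \emph{guided} approximation: a competitor is lifted so as to be compatible with a sequence that has been fixed beforehand. Each of these two ideas has a loose analogue in one half of the proof of Theorem \ref{teo:main}. The Mosco convergence proved in \cite{GV24} is used in Section \ref{sec:stab}.

In Section \ref{sec:prel} we collect the facts that we need about the heat flow and about convergence of spaces.

In Section \ref{sec:nash} we prove iv)$\Rightarrow$i) by a guided approximation of observables. Given a short map into $\R^m$ and a new Lipschitz function, we want to add coordinates that detect the function while the map stays short. Regularizing the two \emph{together} with the heat flow produces a Riemannian metric for which this is possible. The use of the Bakry--\'Emery estimate to keep Lipschitz bounds is as in \cite[Section 7]{GV24}, the metric is a finite dimensional relative of the one in \cite{GM14}, and the iteration follows the pattern of \cite{Pe11}.

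Section \ref{sec:constr} proves i)$\Rightarrow$ii) and Theorem \ref{teo:branching}. We build a tower of fibrations in which each new fibre is tiny outside a set of very small measure and opens up on that set. The curvature so created is absorbed by a steep convex weight, as in the classical example of hyperbolic space with a quadratic potential (\cite{WW09}). The weight is then traded for a warped sphere of high dimension, following Lott \cite{Lo03}. Placing a singular geometry on a boundary where the weight vanishes is an idea that comes from the examples of Pan and Wei \cite{PW22}.

In Section \ref{sec:stab} we lift $\ell^2$-valued $1$-Lipschitz maps along sequences converging in concentration. Section \ref{sec:app} contains some applications.

\section{Preliminaries}\label{sec:prel}
\subsection{Some notation}
A \emph{normalized metric measure space} (n.m.m.s.) $(\X,\sfd,\mm)$ is a complete separable metric space with a Borel probability measure of full support. Closed manifolds are connected and carry the normalized volume. We write $\len(\gamma)\in[0,\infty]$ for the length of a continuous curve and $|\dot\gamma|$ for the metric speed of a Lipschitz one.

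The asymptotic Lipschitz constant $\lipa f(x)\coloneqq\lim_{r\downarrow0}\Lip(f|_{B(x,r)})$ is upper semicontinuous. The Cheeger energy $\ch$ is the $L^2$-relaxation of $f\mapsto\frac12\int(\lipa f)^2\,\d\mm$ from bounded Lipschitz functions. A n.m.m.s.\ is $\RCD(K,\infty)$ if it is $\CD(K,\infty)$ and $\ch$ is a quadratic form. In this case $2\ch(f)=\int\Gamma(f,f)\,\d\mm$, where $\Gamma$ is symmetric, bilinear and nonnegative, and $\Gamma(f)\coloneqq\Gamma(f,f)\leq(\lipa f)^2$ a.e.\ for Lipschitz $f$. For $u:\X\to\R^m$ we denote by $\Gamma(u)$ the matrix with entries $\Gamma(u_i,u_j)$. If $u$ is bounded and $L$-Lipschitz, testing with countably many vectors gives $0\leq\Gamma(u)\leq L^2I$ a.e.

\subsection{The heat flow}
The following facts are proved in \cite[Section 6]{AGS14}, \cite{AGMR15} and \cite[Section 3]{AGS15}. The last item is Wang's Harnack inequality, in the form given in \cite{Li16}.

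\begin{prop}\label{prop:heat}
Let $\X$ be $\RCD(K,\infty)$. Then $\X$ is a length space. There are probability measures $\mathsf p_{t,x}\ll\mm$, with $\mathsf p_{t,x}\weakto\delta_x$ as $t\downarrow0$, such that $P_tf(x)\coloneqq\int f\,\d\mathsf p_{t,x}$ is a representative of the heat flow of $f\in L^\infty(\mm)$. For such $f$ and $t>0$:
\begin{enumerate}[i)]
\item $P_tf$ is Lipschitz;
\item if $f$ is Lipschitz, then $(\lipa P_tf)^2\leq e^{-2Kt}P_t\Gamma(f)$ at every point;
\item $(P_tf)^2(x)\leq P_t(f^2)(y)\,e^{c\,\sfd^2(x,y)}$ for all $x,y$, where $c=c(K,t)>0$.
\end{enumerate}
\end{prop}

Let $u:\X\to\R^m$ be bounded and Lipschitz. The maps $P_tu$, $t\leq1$, are equi-Lipschitz, so $P_tu\to u$ uniformly on compact sets as $t\downarrow0$. Applying ii) to the functions $\langle\theta,u\rangle$ we see that, along any Lipschitz curve $\gamma$ and for a.e.\ $s$,
\begin{equation}\label{eq:BE}
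\big\langle\theta,(P_tu\circ\gamma)'_s\big\rangle^2\leq e^{-2Kt}\,\big\langle P_t\Gamma(u)(\gamma_s)\,\theta,\theta\big\rangle\,|\dot\gamma_s|^2\qquad\forall\theta\in\R^m.
\end{equation}

\subsection{Convergence of spaces}
Compact n.m.m.s.\ $\X_n$ converge to $\X$ in the mGH sense if there are Borel maps $\Phi_n:\X_n\to\X$ and $\eps_n\to0$ such that $\Phi_n$ changes distances by at most $\eps_n$, has $\eps_n$-dense image, and $(\Phi_n)_\#\mm_n\weakto\mm$. This implies convergence in concentration (\cite{Sh16}).

If $\X_n\to\X$ in concentration, then by \cite{FS13} there are Borel \emph{projections} $p_n:\X_n\to\X$ with $(p_n)_\#\mm_n\weakto\mm$ such that the Hausdorff distance, for convergence in measure, between $\Lip_1(\X_n)$ and $p_n^*\Lip_1(\X)$ tends to $0$. For $\varphi\in C_b(\X)$ we write $\varphi_n\to\varphi$ if $\|\varphi_n-\varphi\circ p_n\|_{L^2(\mm_n)}\to0$. If also $\ch(\varphi_n)\to\ch(\varphi)$, we call $(\varphi_n)$ a \emph{recovery sequence}.

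\begin{thm}[{\cite[Sections 6 and 7]{GV24}}]\label{teo:GV}
Let $\X_n$ be $\RCD(K,\infty)$ spaces converging in concentration to $\X$, and let $\varphi\in C_b(\X)$.
\begin{enumerate}[i)]
\item If $\varphi_n\to\varphi$, then $\ch(\varphi)\leq\limi_n\ch(\varphi_n)$.
\item If $\varphi$ is $L$-Lipschitz, it has a uniformly bounded recovery sequence made of $L$-Lipschitz functions.
\end{enumerate}
\end{thm}

\section{Embeddings in Hilbert space}\label{sec:nash}
In this section $(\X,\sfd,\mm)$ is an $\RCD(K,\infty)$ space and $C\subset\X$ is compact. Our goal is the following result.

\begin{thm}\label{teo:nash}
The metric space $(C,\sfd)$ has a Nash embedding.
\end{thm}

\subsection{A ``guided extension'' procedure}
Suppose that $F:\X\to\R^m$ and $\varphi:\X\to\R$ are both short. The pair $(F,\varphi)$ is in general not short, since $\d\varphi$ may point in a direction that $F$ already uses. The matrix $\Gamma(F,\varphi)$ records this overlap, and the heat flow turns it into a Lipschitz function on $\X$.

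\begin{prop}[Guided extension]\label{prop:guided}
Let $m\geq0$, let $F:\X\to\R^m$ and $\varphi:\X\to\R$ be bounded with Lipschitz constants smaller than $1$, and let $\eps>0$. Then there are $m'\geq1$, a bounded map $F^+=(\tilde F,H):\X\to\R^m\times\R^{m'}$ with $\Lip(F^+)<1$, and $\psi\in C^\infty_c(\R^{m+m'})$ such that
\begin{equation}\label{eq:guided}
|\tilde F-F|<\eps,\qquad|\psi\circ F^+-\varphi|<\eps,\qquad|\nabla\psi|\circ F^+<1\qquad\text{on }C.
\end{equation}
\end{prop}

\begin{proof}
Let $L<1$ be a Lipschitz constant for both $F$ and $\varphi$, and put $u\coloneqq(F,\varphi)$. Write points of $\R^{m+1}$ as $z=(\bar z,z_*)\in\R^m\times\R$. For a symmetric matrix $w$ of order $m+1$, let $\bar w$ be its upper left $m\times m$ block and $w_*$ its last diagonal entry. The set
\[
U\coloneqq\{w:\ w>0,\ \bar w<I,\ w_*<1\}
\]
is open in the space of symmetric matrices. Choose $\delta>0$ and $t>0$ so small that $(1+\delta)e^{-2Kt}L^2+\delta<1$ and $|P_tu-u|<\eps$ on $C$, and define
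\[
W\coloneqq(1+\delta)e^{-2Kt}P_t\Gamma(u)+\delta I.
\]
By Proposition \ref{prop:heat}, $W$ is Lipschitz. Since $\Gamma(u)\geq0$, $\Gamma(F)\leq L^2I$ and $\Gamma(\varphi)\leq L^2$, it takes values in a compact subset of $U$.

Fix $\lambda>0$ with $L_1^2\coloneqq(1+\delta)^{-1}+\lambda\Lip(W)^2<1$, and equip $N\coloneqq\R^{m+1}\times U$ with the Riemannian metric
\[
g\coloneqq\langle w^{-1}\d z,\d z\rangle+\lambda|\d w|^2.
\]
Consider the map $E\coloneqq(P_tu,W):\X\to N$, whose image is relatively compact. Let $\gamma$ be a Lipschitz curve in $\X$ and $v\coloneqq(P_tu\circ\gamma)'$. Choosing $\theta=W(\gamma_s)^{-1}v_s$ in \eqref{eq:BE} we get
\[
\langle W(\gamma_s)^{-1}v_s,v_s\rangle\leq(1+\delta)^{-1}|\dot\gamma_s|^2.
\]
Hence the $g$-speed of $E\circ\gamma$ is at most $L_1|\dot\gamma|$.

Let $\Pi z\coloneqq\bar z$. The condition $\bar w=\Pi w\Pi^T<I$ says that $\|\Pi w^{1/2}\|<1$, which is the same as $\Pi^T\Pi<w^{-1}$. Therefore $g-|\d\bar z|^2$ is a Riemannian metric on $N$. Let $N_0$ be a relatively compact open neighbourhood of the closure of $E(\X)$. By Nash's theorem \cite{Na56} there is a smooth isometric embedding $\iota$ of $(N_0,g-|\d\bar z|^2)$ in some $\R^{m'}$. Then $J\coloneqq(\bar z,\iota)$ is an isometric embedding of $(N_0,g)$ in $\R^{m+m'}$.

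Set $F^+\coloneqq J\circ E$. This map is bounded, and it is $L_1$-Lipschitz because $\X$ is a length space. Its first component is $\tilde F=P_tF$, which gives the first bound in \eqref{eq:guided}.

Finally, $|\d z_*|_g^2=w_*<1$ on $N$. Extend $z_*\circ J^{-1}$ to a tubular neighbourhood of $J(N_0)$ by making it constant on the normal fibres, and multiply by a cut-off function equal to $1$ near $F^+(C)$. The resulting $\psi$ satisfies $\psi\circ F^+=P_t\varphi$ and $|\nabla\psi|^2\circ F^+=W_*<1$ on $C$.
\end{proof}

\subsection{The iteration}
\begin{proof}[Proof of Theorem \ref{teo:nash}]
By the separability of $C^0(C)$, McShane's extension, truncation and scaling, there are bounded functions $\varphi_k:\X\to\R$ with $\Lip(\varphi_k)<1$ such that every $1$-Lipschitz function on $C$ is the uniform limit on $C$ of a subsequence.

We define bounded maps $F_k:\X\to\R^{m_k}$ with $\Lip(F_k)<1$, functions $\psi_k$ and numbers $\delta_k\in(0,1/k)$ by induction, starting from $m_0=0$. Apply Proposition \ref{prop:guided} to $F_{k-1}$ and $\varphi_k$, with $\eps\leq1/k$ such that $\eps\leq2^{i-k}\delta_i$ for all $1\leq i<k$. Call $F_k$ and $\psi_k$ the result. The inequalities in \eqref{eq:guided} are strict and $C$ is compact, so we can choose $\delta_k$ in such a way that every $G:C\to\R^{m_k}$ with $|G-F_k|\leq\delta_k$ satisfies
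\begin{equation}\label{eq:open}
|\psi_k\circ G-\varphi_k|<1/k,\qquad|\nabla\psi_k|\circ G<1\qquad\text{on }C.
\end{equation}

For $l>k$, the first $m_k$ coordinates of $F_l$ and of $F_{l-1}$ differ on $C$ by at most $2^{k-l}\delta_k$. As $l\to\infty$ they converge to a $1$-Lipschitz map $G_k:C\to\R^{m_k}$ with $|G_k-F_k|\leq\delta_k$, so that \eqref{eq:open} holds for $G_k$. The maps $G_k$ are the truncations of a single map $G:C\to\R^{\mathbb N}$. Fix $x_0\in C$. Then $F\coloneqq G-G(x_0)$ takes values in $\ell^2$ and is $1$-Lipschitz.

If $F(x)=F(y)$, then \eqref{eq:open} gives $|\varphi_k(x)-\varphi_k(y)|<2/k$ for all $k$, hence $x=y$. Now let $\gamma:[a,b]\to C$ be continuous with $\len(F\circ\gamma)<\infty$. The curve $G_k\circ\gamma$ is rectifiable and $|\nabla\psi_k|<1$ along it, so
\[
|\varphi_k(\gamma_b)-\varphi_k(\gamma_a)|\leq\len(G_k\circ\gamma)+\tfrac2k\leq\len(F\circ\gamma)+\tfrac2k.
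\]
Along a subsequence with $\varphi_k\to\sfd(\cdot,\gamma_a)$ this yields $\sfd(\gamma_a,\gamma_b)\leq\len(F\circ\gamma)$. Applying this to the pieces of an arbitrary partition, we obtain $\len(\gamma)\leq\len(F\circ\gamma)$. The opposite inequality holds because $F$ is $1$-Lipschitz.
\end{proof}

\section{Construction of the limit spaces}\label{sec:constr}
Throughout this section we fix $K\geq0$ and a sequence $(S_i,e_i)_{i\geq1}$, each term of which is either a round sphere of dimension at least $2$ or a point. We put
\[
\Z\coloneqq\prod_{i\geq1}S_i,\qquad\Z_j\coloneqq S_1\times\dots\times S_j,\qquad e^j\coloneqq e_1+\dots+e_j,
\]
and denote by $\pi_j$ the projections onto $\Z_j$. Functions and tensors on $\Z_i$ are tacitly pulled back to $\Z_j$ for $j\geq i$.

We also fix a compact geodesic space $(\Y,\sfd_\Y)$ of diameter $D>0$. We assume that it is a topological subspace of $\Z$ and that
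\begin{equation}\label{eq:hyp}
\len_{\sfd_\Y}(c)=\sup_j\,\len_{e^j}(\pi_j\circ c)\qquad\text{for every continuous curve $c$ in }\Y.
\end{equation}

\begin{thm}\label{teo:constr}
Let $T\coloneqq3D$ and $\X\coloneqq[-T,T]\times\Z$. There are a distance $\sfd$ on $\X$ inducing the product topology and a probability measure $\mm$ of full support such that:
\begin{enumerate}[i)]
\item the map $y\mapsto(T,y)$ is an isometric embedding of $\Y$;
\item $(\X,\sfd,\mm)$ is an mGH limit of closed Riemannian manifolds with $\ric>K$;
\item if $S_i$ is a point for all $i\geq2$, then $(-T,T)\times S_1$ has full measure, and on it $\sfd$ and $\mm$ come from a smooth Riemannian metric and a smooth positive density.
\end{enumerate}
\end{thm}

The slices $\{t\}\times\Z$ will expand as $|t|$ grows. This makes even convex functions of $t$ convex on $\X$, and a steep enough one compensates any curvature. The expansion must also be slow enough that leaving the slice $t=T$ gives no shortcut between points of $\Y$. All curvature estimates reduce to the following observation.

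\begin{lm}\label{lm:absorb}
Let $A_0,A_1$ be continuous symmetric $2$-tensors on a compact Riemannian manifold $(N,g)$, possibly with boundary, and let $E\subset N$. Assume that $A_1\geq0$, that $A_0>Kg$ on $E$, and that $A_1>0$ on $N\setminus E$. Then there is $\delta>0$ such that $A_0+\Lambda A_1\geq(K+\delta)g$ for all large $\Lambda$.
\end{lm}

\begin{proof}
The open sets $\{v:A_0(v,v)+\Lambda A_1(v,v)>K+1/\Lambda\}$ increase with $\Lambda$ and cover the unit tangent bundle, which is compact.
\end{proof}

\subsection{Approximation from below}
\begin{lm}\label{lm:below}
There are smooth functions $\lambda_j:\Z_j\to[1,\infty)$, with $\lambda_j\geq\lambda_{j-1}$ and $\lambda_j=1$ on $\Y_j\coloneqq\pi_j(\Y)$, such that the distances $\varrho_j$ of the metrics $g_j\coloneqq\lambda_je^j$ satisfy
\[
\eps_j\coloneqq\max_{y,y'\in\Y}\big(\sfd_\Y(y,y')-\varrho_j(\pi_jy,\pi_jy')\big)\downarrow0.
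\]
\end{lm}

\begin{proof}
Let $\beta_j\geq0$ be a smooth function on $\Z_j$ which vanishes on $\Y_j$ and is at least $(4jD)^2$ at the points whose $e^j$-distance from $\Y_j$ is at least $\frac1{2j}$. Put $\lambda_j\coloneqq1+\beta_1+\dots+\beta_j$. The continuous functions $(y,y')\mapsto\varrho_j(\pi_jy,\pi_jy')$ increase with $j$, and by \eqref{eq:hyp} they are bounded by $\sfd_\Y$. By Dini's theorem it suffices to show that their pointwise limit is $\sfd_\Y$.

Fix $y,y'$, let $A\leq D$ be the limit, and let $c_j:[0,1]\to\Z_j$ be constant speed minimizing $g_j$-geodesics from $\pi_jy$ to $\pi_jy'$. Passing from $e^j$-distance $\frac1{2j}$ to $e^j$-distance $\frac1j$ from $\Y_j$ requires $g_j$-length at least $2D$. Hence $c_j$ stays within $e^j$-distance $\frac1j$ of $\Y_j$.

For $j\geq i$ the curves $\pi_i\circ c_j$ are $A$-Lipschitz with respect to $e^i$. A diagonal argument gives a continuous curve $c$ in $\Z$, from $y$ to $y'$, such that for every $i$ the curve $\pi_i\circ c$ is $A$-Lipschitz and lies in $\Y_i$. Since $\Y$ is compact, $c$ lies in $\Y$. By \eqref{eq:hyp} we conclude that $\sfd_\Y(y,y')\leq A$.
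\end{proof}

\subsection{The distance}
Put $\eps_0\coloneqq D$ and
\[
s_0\coloneqq2D,\qquad s_j\coloneqq\sqrt{D\eps_{j-1}}+2^{-j}D\quad(j\geq1),\qquad t_j\coloneqq T-s_j.
\]
Then $0<t_0<t_1<\cdots$ and $t_j\to T$. Choose $a_i\in(0,1)$ so small that $a_i\diam(S_i)\leq2^{-i}$ and, if $S_i$ is a sphere, that $(S_i,a_i^2e_i)$ has $\ric>K$. With $g_0\coloneqq0$, define
\[
\bar e^{\,j}\coloneqq\sum_{i\leq j}a_i^2e_i,\qquad b_j\coloneqq g_j-g_{j-1}-a_j^2e_j,\qquad B_j\coloneqq\sum_{i\leq j}b_i=g_j-\bar e^{\,j}.
\]
Notice that $b_j\geq0$ and that $B_j$ is positive definite on $\Z_j$.

Let $\eta_j$ be a smooth even function, nondecreasing in $|t|$, which vanishes exactly for $|t|\leq t_{j-1}$ and equals $1$ for $|t|\geq t_j$. Let $\omega(t)\coloneqq1-(T-|t|)^2/T^2$. On $N_j\coloneqq[-T,T]\times\Z_j$ we consider the metric
\begin{equation}\label{eq:metric}
\hat g_j\coloneqq\d t^2+G^j_t,\qquad G^j_t\coloneqq\bar e^{\,j}+\omega(t)\sum_{i\leq j}\eta_i(t)\,b_i.
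\end{equation}
It is smooth, because all the $\eta_i$ vanish near $t=0$. We allow $j=0$, with $\Z_0$ a point. The following properties can be read from \eqref{eq:metric}.
\begin{itemize}
\item[(a)] $G^j_t$ is even in $t$ and nondecreasing in both $|t|$ and $j$.
\item[(b)] For $t_{j-1}<t<T$ we have $\partial_tG^j_t\geq\omega'(t)\eta_j(t)B_j>0$.
\item[(c)] For $k>j$ and $|t|\leq t_j$ we have $\hat g_k=\hat g_j+\sum_{j<i\leq k}a_i^2e_i$, a Riemannian product.
\item[(d)] For $|t|\geq t_j$ we have $G^j_t=\bar e^{\,j}+\omega(t)B_j\geq\omega(t)g_j$. In particular $G^j_T=g_j$.
\end{itemize}
Let $\sfd_j$ be the length distance of $\hat g_j$, regarded as a pseudodistance on $\X$.

\begin{lm}\label{lm:dist}
The $\sfd_j$ increase to a distance $\sfd$ on $\X$ which induces the product topology, and
\begin{equation}\label{eq:dj}
\sfd_j\leq\sfd\leq\sfd_j+\delta_j,\qquad\text{where }\delta_j\coloneqq2s_j+2^{-j}.
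\end{equation}
Moreover $\sfd\big((T,y),(T,y')\big)=\sfd_\Y(y,y')$ for all $y,y'\in\Y$.
\end{lm}

\begin{proof}
Monotonicity follows from (a). Let $k>j$, take two points of $N_k$, and join their projections by a curve in $N_j$. By (a), truncating the coordinate $t$ to $[-t_j,t_j]$ does not increase the length of this curve. By (c), the truncated curve lifts to $N_k$ with the same length, and the remaining coordinates can be adjusted within $\{|t|\leq t_j\}$ at a cost of at most $2^{-j}$. Two segments in the direction of $t$, each of length at most $s_j$, complete the path. This proves \eqref{eq:dj}.

Thus $\sfd$ is a uniform limit of continuous functions on the compact space $\X\times\X$. It separates points because $\hat g_j\geq\d t^2+\bar e^{\,j}$. Hence it induces the product topology.

Now fix $y,y'\in\Y$ and put $l\coloneqq\sfd_\Y(y,y')$. By (d) we have $G^k_T=e^k$ on $\Y_k$, so \eqref{eq:hyp} gives $\sfd_k((T,y),(T,y'))\leq l$. For the converse, consider a curve of length $\mathcal L$ joining these two points in $N_k$, $k\geq1$, and let $T-s$ be the minimum of $t$ along it. If $s>s_1$, then $\mathcal L\geq2s\geq D\geq l$. Otherwise let $j\in\{1,\dots,k\}$ be the largest index with $s\leq s_j$. By (a) and (d), along the curve we have $G^k_t\geq(1-s^2/T^2)g_j$. Minkowski's inequality and Lemma \ref{lm:below} yield
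\[
\mathcal L^2\geq4s^2+\Big(1-\frac{s^2}{T^2}\Big)\big((l-\eps_j)^+\big)^2\geq l^2+3s^2-2D\eps_j.
\]
If $j<k$, then $s^2>s_{j+1}^2\geq D\eps_j$, and so $\mathcal L\geq l$. In all cases $\mathcal L^2\geq l^2-2D\eps_k$, and we conclude by letting $k\to\infty$.
\end{proof}

\subsection{The measure}
For a function $\kappa$ of $t$ alone, the Hessian with respect to $\hat g_j$ is
\begin{equation}\label{eq:hess}
\hess\kappa=\kappa''\,\d t^2+\tfrac12\kappa'\,\partial_tG^j_t.
\end{equation}
Let $\nu$ be the product on $\Z$ of the normalized volumes of the $S_i$. Let $J_j(t,z)$ be the density of the volume of $G^j_t$ with respect to that of $\bar e^{\,j}$. By (c), $J_k=J_j$ on $\{|t|\leq t_j\}$ for $k>j$.

\begin{lm}\label{lm:weight}
There are smooth even functions $V_j$ on $[-T,T]$, $j\geq0$, such that
\begin{equation}\label{eq:BEj}
\ric_{\hat g_j}+\hess V_j>K\hat g_j\qquad\text{on }\{|t|\leq t_j\}
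\end{equation}
and such that, for $j\geq1$, we have $V_j=V_{j-1}$ on $[-t_{j-1},t_{j-1}]$ and
\begin{equation}\label{eq:mass}
\int_{\{t_{j-1}<|t|\leq t_j\}}e^{-V_j}J_j\,\d t\,\d\nu\leq2^{-j}.
\end{equation}
\end{lm}

\begin{proof}
Start with $V_0\coloneqq(K+1)t^2/2$. Given $V_{j-1}$, let $\kappa_j$ be the even function with $\kappa_j''=\eta_j$ and $\kappa_j(0)=0$. It vanishes for $|t|\leq t_{j-1}$ and is positive elsewhere. By \eqref{eq:hess}, (a) and (b), the tensor $A_1\coloneqq\hess\kappa_j$ is nonnegative, and it is positive definite for $t_{j-1}<|t|\leq t_j$. By (c), the inductive hypothesis and the choice of $a_j$, the tensor $A_0\coloneqq\ric_{\hat g_j}+\hess V_{j-1}$ satisfies $A_0>K\hat g_j$ for $|t|\leq t_{j-1}$.

Lemma \ref{lm:absorb}, applied on $[-t_j,t_j]\times\Z_j$, shows that $V_j\coloneqq V_{j-1}+\Lambda\kappa_j$ satisfies \eqref{eq:BEj} for all large $\Lambda$. By dominated convergence, \eqref{eq:mass} holds for large $\Lambda$ as well.
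\end{proof}

The functions $e^{-V_j}J_j$, restricted to $\{|t|\leq t_j\}$, fit together to give a continuous positive function on $(-T,T)\times\Z$. By \eqref{eq:mass} it is integrable with respect to $\d t\,\d\nu$. We let $\mm$ be the probability measure with density proportional to it, which has full support in $\X$.

Let $\mm_j$ be the probability measure on $N_j$ proportional to the restriction of $e^{-V_j}\vol_{\hat g_j}$ to $\{|t|\leq t_j\}$. By construction, $\mm_j$ is the projection on $N_j$ of the normalized restriction of $\mm$ to $\{|t|\leq t_j\}$.

\subsection{Approximation by closed manifolds}
\begin{lm}\label{lm:closed}
For every $j\geq1$ there are a closed Riemannian manifold $M_j$ with $\ric>K$ and a continuous surjection $q_j:M_j\to N_j$ which changes distances by at most $2\pi/j$ and pushes the normalized volume to a measure within $1/j$ of $\mm_j$ in total variation.
\end{lm}

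\begin{proof}
We drop the index $j$ from $\hat g_j$ and $G^j_t$. Choose a smooth even function $\sigma:[-T,T]\to[0,1/j]$ such that
\begin{itemize}
\item $\sigma$ is a positive constant on $[-t_j,t_j]$;
\item $\sigma''<0$ for $t_j<|t|<T$;
\item $\sigma(t)=r\sin\big((T-|t|)/r\big)$ near $\pm T$, for some small $r>0$.
\end{itemize}
To obtain it, write $s=T-|t|$ and integrate a smooth function of $s$ with integral at most $1/j$ which equals $\cos(s/r)$ near $0$, has negative derivative on $(0,s_j)$ and vanishes for $s\geq s_j$. Notice that $|\sigma'|<1$ on $(-T,T)$.

Let $V$ be a smooth even function equal to $V_j$ near $[-t_j,t_j]$ and to $0$ near $\pm T$. For a large integer $n$ put $f\coloneqq\sigma e^{-V/n}$, and consider the warped product
\[
\hat g+f(t)^2g_{S^n}\qquad\text{on }(-T,T)\times\Z_j\times S^n.
\]
Near $t=\pm T$ we have $f=r\sin(s/r)$ and, by (d), $G_t=g_j-(s^2/T^2)B_j$. Hence the metric extends smoothly to $M\coloneqq\Z_j\times S^{n+1}$.

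The Ricci tensor of a warped product has no mixed terms (\cite[Section 9.J]{Be87}). On vectors tangent to the base it equals
\[
\ric_{\hat g}-\frac nf\hess f=A_0+nA_1-\frac{(V')^2}{n}\,\d t^2,
\]
where
\[
A_0\coloneqq\ric_{\hat g}+\hess V+\frac{2\sigma'V'}{\sigma}\,\d t^2,\qquad
A_1\coloneqq-\frac{\sigma''}{\sigma}\,\d t^2-\frac{\sigma'}{2\sigma}\,\partial_tG_t.
\]
Both tensors extend continuously to the compact manifold $N_j$, and $A_1=r^{-2}\d t^2+T^{-2}B_j$ at $t=\pm T$. So $A_1\geq0$, and by (b) it is positive definite for $t_j<|t|\leq T$. On $\{|t|\leq t_j\}$ we have $A_0>K\hat g$ by \eqref{eq:BEj}. By Lemma \ref{lm:absorb}, for large $n$ this block of the Ricci tensor is at least $(K+\delta/2)\hat g$, for some $\delta>0$.

On unit vectors tangent to $S^n$, the Ricci tensor equals
\[
(n-1)\frac{1-(f')^2}{f^2}-\frac{f''}{f}-\frac{f'}{2f}\operatorname{tr}_{G_t}(\partial_tG_t).
\]
Near $\pm T$ we have $f=\sigma$ and $\partial_tG_t=O(s)$, while elsewhere $\sigma$ is bounded below and $f\to\sigma$ in $C^2$ as $n\to\infty$. Hence the last two terms are bounded uniformly in $n$. For the same reason $(1-(f')^2)/f^2$ converges uniformly to $(1-(\sigma')^2)/\sigma^2$, which is positive and equals $r^{-2}$ near $\pm T$. So this block tends uniformly to $+\infty$. By continuity, $\ric>K$ on all of $M$ for large $n$.

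The projection $q:M\to N_j$ is $1$-Lipschitz, and curves in $N_j$ lift with the same length. Thus it changes distances by at most $\pi\max f$, which is at most $2\pi/j$ for large $n$. It pushes the volume to a multiple of $\sigma^ne^{-V}\vol_{\hat g}$. Since $\sigma$ attains its maximum exactly on $[-t_j,t_j]$, after normalization these measures converge to $\mm_j$ in total variation. It remains to take $n$ large enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:constr}]
Item i) is contained in Lemma \ref{lm:dist}. For ii), fix $z^\circ\in\Z$ and let $I_j:N_j\to\X$ be the map that completes a point with the coordinates $z^\circ_i$, $i>j$. By \eqref{eq:dj}, $I_j$ changes distances by at most $\delta_j$, and every $(t,z)\in\X$ is within $\delta_j$ of $I_j(t,\pi_jz)$. Since $\mm(\{|t|\leq t_j\})\to1$, it follows that $(I_j)_\#\mm_j\weakto\mm$. By Lemma \ref{lm:closed}, the maps $I_j\circ q_j:M_j\to\X$ realize the mGH convergence.

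In the situation of iii), property (c) says that the metrics $\hat g_j$, restricted to $\{|t|\leq t_j\}$, fit together to give a smooth metric on $(-T,T)\times S_1$. Truncating $t$ as in the proof of Lemma \ref{lm:dist} shows that its length distance is $\sfd$. The claim on $\mm$ follows from its definition.
\end{proof}

We can now prove the results stated in the introduction. It suffices to construct the spaces for $K\geq0$.

\begin{proof}[Proof of Theorem \ref{teo:branching}]
Let $S_1$ be the unit $2$-sphere and let the other $S_i$ be points. Let $\Y\subset S_1$ be the union of three geodesic arcs of length $1$ leaving the north pole in different directions, with the induced length distance. This is a tripod and \eqref{eq:hyp} holds. The space given by Theorem \ref{teo:constr} is $\RCD(K,\infty)$ by Theorem \ref{teo:stab}. The geodesics of $\Y$ from one leaf to the other two are minimizing in $\X$, and they coincide exactly on their first half.
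\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:main}]
The implication ii)$\Rightarrow$iii) is immediate, iii)$\Rightarrow$iv) follows from Theorem \ref{teo:stab}, and iv)$\Rightarrow$i) is Theorem \ref{teo:nash}.

Assume i) and, discarding a trivial case, that $D\coloneqq\diam\Y>0$. After a translation, the coordinates of the Nash embedding take values in $[-D,D]$. Let each $S_i$ be the $2$-sphere of radius $D$, and identify $[-D,D]$ with a minimizing arc in it. This realizes $\Y$ as a topological subspace of $\Z$. The length of a curve in $\ell^2$ is the supremum of the lengths of its finite dimensional truncations, so \eqref{eq:hyp} holds. Theorem \ref{teo:constr} gives ii).
\end{proof}

\begin{rmk}
The copy of $\Y$ lies in a negligible set, so there is no conflict with essential non-branching. By Theorem \ref{teo:deng}, the dimension of $M_j$ has to diverge whenever $\Y$ is branching.
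\end{rmk}

\section{Stability of the embeddings under convergence in concentration}\label{sec:stab}
In \cite{GV24} the projections $p_n$ are made $1$-Lipschitz by regarding the limit as a subset of $\ell^\infty$, where McShane's extension is available. Under a curvature bound one can work in $\ell^2$ instead.

\begin{thm}\label{teo:lift}
Let $\X_n$ be $\RCD(K,\infty)$ spaces converging in concentration to $\X$, with projections $p_n$. For every $1$-Lipschitz $F:\X\to\ell^2$ there are $1$-Lipschitz maps $F_n:\X_n\to\ell^2$ such that
\[
\mm_n\big(\{|F_n-F\circ p_n|>\eps\}\big)\to0\qquad\forall\eps>0.
\]
\end{thm}

In particular, if $\X$ is compact we can take for $F$ a Nash embedding. Then $\X$ is a subset of $\ell^2$ with its length distance, and $(F_n)_\#\mm_n\weakto F_\#\mm$.

\begin{proof}
The map $F$ is a pointwise limit of bounded maps with finite dimensional range and Lipschitz constant smaller than $1$. Since $(p_n)_\#\mm_n\weakto\mm$, by a diagonal argument we may assume that $F:\X\to\R^m$ is bounded and $L$-Lipschitz, with $0<L<1$.

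By the parallelogram identity and item i) of Theorem \ref{teo:GV}, linear combinations of recovery sequences are recovery sequences. In particular, the energy of the difference of two recovery sequences of the same function tends to $0$. Use item ii) to choose $f_n:\X_n\to\R^m$, with $|f_n|\leq\rho$ for some $\rho$, whose components are $L$-Lipschitz recovery sequences for those of $F$.

Fix $L_1\in(L,1)$ and a finite set $\Theta$ of unit vectors such that $\|A\|\leq(L_1/L)^2\max_{\theta\in\Theta}\langle A\theta,\theta\rangle$ for all symmetric matrices $A\geq0$. For $\theta\in\Theta$, the function $\langle\theta,F\rangle$ has an $L$-Lipschitz recovery sequence $\varphi_{n,\theta}$. Then
\[
\Gamma(\langle\theta,f_n\rangle)^{1/2}\leq L+\Gamma(\langle\theta,f_n\rangle-\varphi_{n,\theta})^{1/2},
\]
and the last term tends to $0$ in $L^2(\mm_n)$. It follows that the functions $\xi_n\coloneqq(\|\Gamma(f_n)\|-L_1^2)^+$, which are bounded by $m$, satisfy $\int\xi_n^2\,\d\mm_n\to0$.

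Let $t>0$ be such that $e^{-Kt}L_1<1$, and choose $\delta,R>0$ with
\begin{equation}\label{eq:slack}
e^{-Kt}(L_1^2+\delta)^{1/2}+\rho/R\leq1.
\end{equation}
Define
\[
E_n\coloneqq\{P_t\xi_n\geq\delta\},\qquad\chi_n\coloneqq1\wedge\frac{\sfd_n(\cdot,E_n)}R,\qquad F_n\coloneqq\chi_nP_tf_n,
\]
with $\chi_n\equiv1$ if $E_n$ is empty. By \eqref{eq:BE}, along a Lipschitz curve $\gamma$ the speed of $P_tf_n$ is at most $e^{-Kt}(L_1^2+P_t\xi_n)^{1/2}|\dot\gamma|$. Since $\chi_n$ vanishes on $E_n$, \eqref{eq:slack} shows that $F_n$ is $1$-Lipschitz.

By the Harnack inequality, $P_t(\xi_n^2)\geq\delta^2e^{-cR^2}$ on $\{\chi_n<1\}$. Therefore
\[
\mm_n(\{\chi_n<1\})\leq\delta^{-2}e^{cR^2}\int\xi_n^2\,\d\mm_n\to0.
\]
By the spectral theorem, $\|P_tf_n-f_n\|^2_{L^2}\leq t\int\operatorname{tr}\Gamma(f_n)\,\d\mm_n\leq mt$. Hence
\[
\lims_n\mm_n\big(\{|F_n-F\circ p_n|>\eps\}\big)\leq4mt/\eps^2\qquad\forall\eps>0,
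\]
and a further diagonal argument, with $t\downarrow0$, concludes the proof.
\end{proof}

\section{Some applications}\label{sec:app}
We begin with examples on both sides of Theorem \ref{teo:main}.

\begin{cor}\label{cor:examples}
Let $K\in\R$. Each of the following spaces embeds isometrically in a compact mGH limit of closed manifolds with $\ric\geq K$:
\begin{itemize}
\item finite connected metric graphs;
\item closed Riemannian and sub-Riemannian manifolds;
\item compact $\RCD(K',\infty)$ spaces, for any $K'\in\R$.
\end{itemize}
On the other hand, a convex body in a finite dimensional normed space embeds isometrically in an $\RCD(K,\infty)$ space only if the norm is Euclidean.
\end{cor}

\begin{proof}
A graph can be drawn in $\R^3$ with edges of the prescribed lengths, by placing its vertices close to each other. For the other two items use \cite{Na56}, \cite{LD13} and Theorem \ref{teo:nash}.

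The last claim is the argument of \cite{LD13}. A Nash embedding $F$ of the body is Lipschitz with values in a Hilbert space, hence differentiable a.e. It preserves the length of segments, so by Fubini's theorem at a.e.\ point we have $|\d F(v)|=\|v\|$ for a countable dense set of vectors $v$, and hence for all $v$.
\end{proof}

Every finite metric space embeds isometrically in a finite graph. Therefore a lower Ricci bound, without a bound on the dimension, imposes no closed condition at all on finite configurations of points.

\begin{cor}
Let $K\in\R$ and $\eps>0$. Every finite metric space can be mapped into a closed Riemannian manifold with $\ric\geq K$ in such a way that distances change by at most $\eps$.
\end{cor}

Branching can also be made to occur in every open set.

\begin{cor}
For every $K\in\R$ there is a compact $\RCD(K,\infty)$ space in which every nonempty open set contains an isometric copy of a tripod.
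\end{cor}

\begin{proof}
Assume $K\geq0$ and let $\X$ be as in Theorem \ref{teo:branching}. Consider the $\ell^2$-product of the spaces $(\X,2^{-k}\sfd,\mm)$, $k\geq1$. It is the mGH limit of its finite subproducts, and these are limits of products of closed manifolds with $\ric\geq K$. So it is $\RCD(K,\infty)$. Any nonempty open set contains an isometric copy of the $k$-th factor for large $k$.
\end{proof}

Finally, the Hilbertian nature of negligible sets can also be expressed through Sobolev calculus. For $\R^n$ the next statement was proved by mollification in \cite{GP21}, and for Riemannian manifolds it is in \cite{LP20}. The case of $\RCD(K,N)$ spaces is due to N\'u\~nez-Zimbr\'on, Pasqualetto and Soultanis. We use the heat flow as a mollifier.

\begin{prop}
Let $(\X,\sfd,\mm)$ be $\RCD(K,\infty)$ and let $\mu$ be any Borel probability measure on $\X$. Then the Cheeger energy $\ch_\mu$ of $(\X,\sfd,\mu)$ is a quadratic form.
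\end{prop}

\begin{proof}
For $f$ bounded and Lipschitz, $Q_t(f)\coloneqq\int P_t\Gamma(f)\,\d\mu$ is quadratic in $f$. Since $P_tf\to f$ in $L^2(\mu)$, item ii) of Proposition \ref{prop:heat} gives $2\ch_\mu(f)\leq\limi_{t\downarrow0}Q_t(f)$. Since $\mathsf p_{t,x}\weakto\delta_x$ and $\lipa f$ is bounded and upper semicontinuous, we also have $\lims_{t\downarrow0}Q_t(f)\leq\int(\lipa f)^2\,\d\mu$. Thus, for $f,g$ bounded and Lipschitz,
\[
\ch_\mu(f+g)+\ch_\mu(f-g)\leq\limi_{t\downarrow0}\big(Q_t(f)+Q_t(g)\big)\leq\int(\lipa f)^2+(\lipa g)^2\,\d\mu.
\]
By relaxation, $\ch_\mu(f+g)+\ch_\mu(f-g)\leq2\ch_\mu(f)+2\ch_\mu(g)$ for all $f,g\in L^2(\mu)$. The same inequality, applied to $f+g$ and $f-g$, gives the opposite one.
\end{proof}

\begin{rmk}
The iteration of Section \ref{sec:nash} adds coordinates at each step. We do not know whether a compact $\RCD(K,N)$ space with $N<\infty$ always has a Nash embedding with finite dimensional range.
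\end{rmk}

\end{document}
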